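\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand\Z{\mathbb Z}\newcommand\Q{\mathbb Q}\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}\newcommand\F{\mathbb F}\newcommand\A{\mathbb A}
\newcommand\g{\mathfrak g}\newcommand\eps{\varepsilon}
\DeclareMathOperator\GL{GL}\DeclareMathOperator\SL{SL}
\DeclareMathOperator\PGL{PGL}\DeclareMathOperator\PSL{PSL}
\DeclareMathOperator\GSp{GSp}\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\End{End}\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\Ad{Ad}\DeclareMathOperator\As{As}
\DeclareMathOperator\AI{AI}\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\tr{tr}\DeclareMathOperator\diag{diag}
\DeclareMathOperator\Fr{Fr}

\begin{document}

\title[$L$-functions of K3 surfaces and abelian fourfolds]{$L$-functions of K3 surfaces with real multiplication and of abelian fourfolds of types III and IV}
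\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the meromorphic continuation and the functional equation of the Hasse--Weil $L$-function for three classes of varieties over totally real fields. They are the K3 surfaces whose transcendental cohomology has dimension three over a field of real multiplication, the abelian fourfolds whose geometric endomorphism algebra is a definite quaternion algebra, and those for which it is a quartic CM field. In each case the cohomology is governed by two-dimensional projective Galois representations with irregular weights. We tensor them with dihedral representations so that they resemble the cohomology of an abelian surface, and we deduce that they come potentially from Hilbert modular forms of weights one and two.
\end{abstract}

\maketitle

\section{Introduction}

A K3 surface has \emph{real multiplication} if the Hodge endomorphisms of its rational transcendental cohomology $T$ form a totally real field $F\neq\Q$. One then has $\dim_FT\geq3$ (see \cite{vG}), and we call the real multiplication \emph{maximal} if equality holds. This is automatic in geometric Picard rank $16$ or $13$. A geometrically simple abelian fourfold is of \emph{type III} if its geometric endomorphism algebra is a definite quaternion algebra over $\Q$. Finally, we call an abelian variety of dimension $2d\geq 4$ \emph{of unitary type} if this algebra is a CM field of degree $2d$, acting on the tangent space with signature $(1,1)$ at one place and with definite signature at the others. For fourfolds the condition on the signature always holds (see \cite{MZ}).

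The Hasse--Weil conjecture predicts that the $L$-functions of these varieties continue meromorphically to $\C$ and satisfy a functional equation. Boxer, Calegari, Gee and Pilloni \cite{BCGP} proved it for abelian surfaces over totally real fields, and their results also apply to some K3 surfaces of Picard rank at least $17$. A K3 surface with real multiplication has Picard rank at most $16$. Abelian varieties that are potentially of $\GL_2$-type were studied by Fit\'e and Guitart \cite{FG}. Very recently Mudigonda \cite{Mu} proved potential automorphy for several classes of fourfolds with extra endomorphisms. Type III and the quartic CM case are listed as open in \cite[Table 1]{Mu}.

The three classes share a difficulty. Their cohomology is built from representations $r$ with values in $\PGL_2$, whose Hodge--Tate weights differ by $1$ at some places and coincide at the others. Thus $r$ is irregular. Moreover the differences do not all have the same parity, so $r$ has no geometric lift to $\GL_2$ over a totally real field.

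In this article we prove the conjecture for $H^2$ of the K3 surfaces above and for $H^1$ of the abelian varieties above, over every totally real field (Theorem \ref{th:main}). The idea is to tensor $r$ with a dihedral representation whose weights differ exactly where those of $r$ coincide. The two parity obstructions cancel, and the product has the weights of an abelian surface. We prove its potential automorphy with the lifting theorem of \cite{BCGP}, and then remove the dihedral factor. Like \cite{BCGP}, we rely on Arthur's classification for $\GSp_4$ \cite{GT}. We do not prove holomorphy.

Several steps follow known patterns. Twisting forms of mixed parity by characters of CM fields, and patching over these fields, goes back to \cite{BR}, \cite{Pa} and \cite{DLP}. The search for ordinary primes is in the spirit of \cite{No}, the passage between two primes is modelled on \cite[Section 9]{BCGP}, and the separation of an induced representation by twists on \cite{Ta}.

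Section \ref{sec:curve} introduces the representations $r$ and finds primes at which they behave well. Section \ref{sec:sympl} constructs the four-dimensional representations and proves that they are potentially automorphic. In Section \ref{sec:hilbert} we pass to Hilbert modular forms, and in Section \ref{sec:L} to $L$-functions. Section \ref{sec:ex} contains two examples.

\section{Varieties of curve type and projective representations}\label{sec:curve}

For every $\ell$ we fix an isomorphism $\overline\Q_\ell\simeq\C$, and we use it to identify algebraic Hecke characters with $\ell$-adic characters. Frobenius elements are geometric, so the cyclotomic character $\eps$ corresponds to $|\cdot|$. The unramified character that sends Frobenius to $a$ is denoted $\lambda_a$. If $p$ splits completely in a totally real field, the isomorphism identifies the places above $p$ with the real places.

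Let $X$ be an abelian variety or a K3 surface over a totally real field $K$, and let $H$ be $H^1(X)$ or $H^2(X)(1)$ respectively. Hodge classes in the tensor spaces of $H$ are absolutely Hodge \cite[I 2.11, II 6.26]{DMOS}. Hence the Lie algebra $\g$ of the derived Mumford--Tate group is a submotive of $\End(H)$ defined over $K$. We write $\g_\tau$, $\g_\ell$ and $\g_{\rm dR}$ for its Betti, $\ell$-adic and de Rham realizations. Its Hodge types are among $(-1,1)$, $(0,0)$ and $(1,-1)$.

Suppose that $h^{1,-1}(\g)=1$. Every $\Q$-simple factor of $\g_\tau$ contributes to this number, so $\g_\tau$ is $\Q$-simple. It is therefore the trace zero part of a quaternion algebra over a totally real field $F$, split at exactly one real place. We say that $X$ is \emph{of curve type} if in addition $d=[F:\Q]>1$.

The varieties of the introduction are of curve type. For the K3 surfaces $\g_\tau=\mathfrak{so}_F(T)$, by \cite{Za}. In type III, $\g_\tau$ is a form of $\mathfrak{so}_4$ with real points $\mathfrak{sl}_2(\R)\oplus\mathfrak{su}(2)$, by \cite{MZ}. In unitary type, $\g_\tau$ is a non-zero subalgebra of the special unitary algebra of a hermitian plane over the CM field. It contains the non-compact real factor and is defined over $\Q$, so it is the whole algebra.

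The field $F$ is the endomorphism algebra of the motive $\g$ over $\overline K$, so $G_K$ acts on it. Let $K_F$ be the field cut out by this action.

\begin{proposition}\label{prop:real}
The field $K_F$ is totally real. The complex conjugation at a real place $\tau$ acts on $\g_\ell$ through a non-trivial $F$-linear involution of $\g_\tau$.
\end{proposition}
\begin{proof}
It acts through the real Frobenius. This is an automorphism of the Lie algebra $\g_\tau$, and it is non-trivial because it exchanges $\g^{1,-1}$ and $\g^{-1,1}$. It preserves the unique non-compact factor of $\g_\tau\otimes\R$. Hence the automorphism that it induces on $F$ fixes an embedding $F\to\R$, and is the identity.
\end{proof}

The action of $F$ on the line $\mathrm{Fil}^1\g_{\rm dR}\otimes K_F$ gives a Galois equivariant embedding $F\subset K_F$. \emph{Until the end of Section \ref{sec:hilbert} we assume that $K=K_F$.} Each embedding $\sigma\colon F\to\R$ singles out a simple factor of $\g_\ell\otimes\overline\Q_\ell$. The action on this factor is $\Ad r_{\sigma,\ell}$ for a homomorphism
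\[ r_{\sigma,\ell}\colon G_K\longrightarrow\PGL_2(\overline\Q_\ell). \]
We denote by $\Sigma_\sigma$ the set of real places of $K$, or of a totally real extension of $K$, that lie above $\sigma$. It is a proper non-empty subset of the real places.

We fix a finite extension $L/K$ and an abelian variety $A/L$ with the same motive $\g$. This is $X_L$, or the Kuga--Satake variety if $X$ is a K3 surface. Let $G$ be its Mumford--Tate group. We take $L$ so large that all endomorphisms are defined over $L$ and the $\ell$-adic monodromy groups are connected subgroups of $G$. We will use three known facts.
\begin{itemize}
\item[(F)] (Faltings, see \cite[2.7]{De}.) For every finite $L'/L$, the algebra spanned by $G_{L'}$ in $\End H^1(A,\Q_\ell)$ is the commutant of $\End(A)$. The same holds with coefficients in $\F_\ell$ for almost all $\ell$.
\item[(B)] (Blasius \cite{Bl}.) Hodge classes on powers of $A$ are compatible with the $p$-adic comparison isomorphism. So the Hodge--Tate weights of $\Ad r_{\sigma,p}$ are $(-1,0,1)$ at the embeddings in $\Sigma_\sigma$ and $(0,0,0)$ at the others.
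\item[(K)] (Kisin \cite[Corollary 2.3.1]{Ki}.) For almost every place $w$ of $L$ there is $\gamma_w\in G(\Q)$ that is geometrically conjugate to the $\ell$-adic Frobenius at $w$ for all $\ell$ prime to $w$, and to the linearized crystalline Frobenius.
\end{itemize}
By (K), the number $\tr\Ad r_{\sigma,\ell}(\Fr_w)$ does not depend on $\ell$.

\begin{proposition}\label{prop:primes}
Every $r_{\sigma,\ell}$ has Zariski dense image. There are infinitely many primes $p$, completely split in $K$, such that every $r=r_{\sigma,p}$ takes values in $\PGL_2(\Z_p)$ and has the following properties.
\begin{enumerate}
\item Complex conjugations are conjugate to $\diag(1,-1)$.
\item If $v\mid p$ lies in $\Sigma_\sigma$, then $r|_{G_{K_v}}$ lifts to a representation $r_v\simeq\left(\begin{smallmatrix}\lambda_a&*\\0&\eps^{-1}\end{smallmatrix}\right)$ over $\Z_p$, with $a\neq1$.
\item If $v\mid p$ does not lie in $\Sigma_\sigma$, then $r|_{G_{K_v}}$ lifts to an unramified representation $r_v$ over $\Z_p$ whose Frobenius has distinct eigenvalues modulo $p$.
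\item The image of $\bar r$ contains $\PSL_2(\F_p)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that $r_{\sigma,\ell}(G_{L'})$ lies in a Borel subgroup, for some finite $L'/L$. Then $G_{L'}$ acts through a proper parabolic subgroup of $G$, so it preserves a filtration of $H^1(A,\overline\Q_\ell)$ that $G$ does not preserve. This contradicts (F), and the density follows. For a fixed $L'$ the same argument applies modulo almost all $\ell$.

Consider the large primes $p$ that split completely in $L$ and in the splitting fields of the Cartan subalgebras fixed by the involutions of Proposition \ref{prop:real}. For them the natural Galois stable lattice in $\g_p$ is $\mathfrak{sl}_2(\Z_p)^d$. Thus $r$ takes values in $\PGL_2(\Z_p)$, and (1) holds.

Let $w\mid p$ be a place of $L$. Let $1,a_\sigma,a_\sigma^{-1}$ be the eigenvalues of $\gamma_w$ on the factor of $\g$ indexed by $\sigma$, and put
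\[ D_w=\prod_\sigma(2-a_\sigma-a_\sigma^{-1})\in\Q. \]
The $a_\sigma$ are quotients of Weil numbers of the same weight. So $0\leq D_w\leq4^d$, and $D_w$ is integral away from $p$. They are also crystalline eigenvalues. By (B) and weak admissibility, one factor of $D_w$ has $p$-adic valuation at least $-1$, and the others are integral. Hence either $D_w\in\{0,\dots,4^d\}$, or that factor has valuation $-1$ and the others are units.

As a function on the connected $\ell$-adic monodromy group, the product vanishes at the identity. It does not vanish identically, since none of its factors does. By Chebotarev's theorem the first alternative has density zero, and we discard the primes below such places $w$. In the second alternative, the representation $\Ad r$ with weights $(-1,0,1)$ has slopes $(-1,0,1)$, so it is ordinary. This gives (2), where $a\neq1$ because $a/p$ has complex absolute value $1$. The remaining representations are crystalline with weights zero, hence unramified, and $a_\sigma\not\equiv1$. This gives (3).

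If (4) fails we use Dickson's classification. By (2) the image of $\bar r$ contains an element of order $p-1$, so it is not exceptional. If it lies in the normalizer of a Cartan subgroup, the inertia groups above $p$ have cyclic image of order $1$ or $p-1$, contained in the Cartan subgroup. So in every case $\bar r(G_{L'})$ lies in a Borel subgroup over $\overline\F_p$, where $L'$ is the compositum of the quadratic extensions of $L$ that are unramified at the places of good reduction of $A$. We have seen that this is impossible for large $p$.
\end{proof}

\section{Symplectic representations of dimension four}\label{sec:sympl}

We first recall the results of \cite{BCGP} that we need. An $\ell$-adic representation and an automorphic representation of $\GL_n$ \emph{match at} a place $v\nmid\ell$ if they define the same semisimplified representation of the local Weil group. They \emph{match} if they do so at almost all places.

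Let $I$ be the representation of $W_\R$ induced from $z\mapsto z/|z|$. By a \emph{Siegel representation} we mean a unitary cuspidal representation $\Pi$ of $\GL_4(\A_K)$ such that $L^S(s,\Pi,\wedge^2)$ has a pole at $s=1$ and the parameter at every real place is $I\oplus I$. Up to normalization, these are the transfers of the forms of general type and parallel weight two on $\GSp_4$ \cite[Section 2.9]{BCGP}. We call $\Pi$ \emph{ordinary at $p$} if it is unramified above $p$ and the Satake parameters of $\Pi|\cdot|^{-1/2}$ at these places have valuations $0,0,1,1$.

A subgroup $\Gamma\subset\Sp_4(\F_p)$ is \emph{enormous} if it is absolutely irreducible, $H^1(\Gamma,\mathfrak{sp}_4)=0$, and every simple submodule of $\mathfrak{sp}_4\otimes\overline\F_p$ has a non-zero vector fixed by some element of $\Gamma$ with four distinct eigenvalues. Let $p>2$ split completely in $K$. We call $\rho\colon G_K\to\GSp_4(\overline\Z_p)$ \emph{admissible} if it satisfies the following conditions.
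\begin{itemize}
\item Its multiplier is $\eps^{-1}$, and it is pure at every finite place.
\item At each $v\mid p$ it has an unramified Lagrangian subrepresentation, on which Frobenius has residually distinct eigenvalues.
\item The reduction $\bar\rho$ takes values in $\GSp_4(\F_p)$, and $\bar\rho(G_{K(\zeta_{p^n})})$ is enormous for all $n\geq 1$.
\item Some element in the image of $\bar\rho$ has a multiplier that is neither $1$ nor a quotient of two of its eigenvalues.
\end{itemize}
The last two conditions imply that $\bar\rho$ is vast and tidy in the sense of \cite[Section 7.5]{BCGP}.

\begin{theorem}[Mok; Boxer--Calegari--Gee--Pilloni]\label{th:bcgp}\
\begin{enumerate}
\item If $\Pi$ is a Siegel representation, then for every $\ell$ there is a semisimple $\ell$-adic representation of $G_K$ that matches $\Pi|\cdot|^{-1/2}$ at all finite $v\nmid\ell$.
\item Let $\rho$ be admissible. Suppose that $\bar\rho$ has a symplectic lift with multiplier $\eps^{-1}$ that is pure at every finite place and matches $\Pi'|\cdot|^{-1/2}$, for a Siegel representation $\Pi'$ ordinary at $p$. Then $\rho$ matches $\Pi|\cdot|^{-1/2}$ for a Siegel representation $\Pi$.
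\end{enumerate}
\end{theorem}
For (1) see \cite{Mo} and \cite[Section 2.7]{BCGP}. Part (2) is \cite[Theorem 8.4.1]{BCGP}; the form that it produces is of general type because $\rho$ is irreducible.

Let $\mathcal N\subset\GL_2$ be the group of monomial matrices and $\mathcal D$ its diagonal subgroup. A monomial matrix with non-zero entries $x,y$ multiplies the hyperbolic quadratic form by $xy$. Hence $\GL_2\otimes\mathcal N\subset\GSp_4$.

\begin{lemma}\label{lem:image}
Let $p>33$, and let $\bar\rho\colon G_K\to\GSp_4(\F_p)$ have multiplier $\bar\eps^{-1}$ and image $\Gamma'$. The last two conditions of admissibility hold in each of the following cases.
\begin{itemize}
\item[(a)] The group $\Gamma'$ lies in $\GL_2\otimes\mathcal N$ but not in $\GL_2\otimes\mathcal D$, it contains $\SL_2(\F_p)\otimes\diag(u,u^{-1})$ for all $u\in\F_p^\times$, and the multiplier is surjective on $\Gamma'\cap(\GL_2\otimes\mathcal D)$.
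\item[(b)] The group $\Gamma'$ is the normalizer of the diagonal torus.
\end{itemize}
\end{lemma}
\begin{proof}
The group $\Gamma=\Gamma'\cap\Sp_4$ is absolutely irreducible. It has no quotient of order $p$, so it is the image of every $G_{K(\zeta_{p^n})}$. It contains a diagonal element with distinct eigenvalues.

In case (a), $\SL_2(\F_p)$ has index prime to $p$ in $\Gamma$, and its $H^1$ with coefficients in $\F_p$ and in $\mathfrak{sl}_2$ vanishes. So $H^1(\Gamma,\mathfrak{sp}_4)=0$. The module $\mathfrak{sp}_4$ is the sum of the non-isomorphic simple modules $\mathfrak{sl}_2\otimes1$, $1\otimes\mathfrak{so}_2$ and $\mathfrak{sl}_2\otimes J$, where $J$ is the space of antidiagonal matrices. Diagonal elements have fixed vectors in the first two. The group $\Gamma$ contains an element $\diag(a,b)\otimes j$ with $j\in J$ and $a\neq\pm b$. This element has distinct eigenvalues and fixes $\diag(1,-1)\otimes j$.

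In case (b) the order of $\Gamma$ is prime to $p$. The simple submodules are the Cartan subalgebra, the sum of the long root spaces, and the sum of the short root spaces. Choose $a$ with $a^4\neq1$. For the second module use $\left(\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right),\diag(a,a^{-1})\right)\in\SL_2\times\SL_2$. For the third use $\left(\begin{smallmatrix}0&a\\a&0\end{smallmatrix}\right)$ in the Siegel Levi subgroup. Each has distinct eigenvalues, and fixes its own antidiagonal matrix viewed in the Lie algebra.

In both cases $\Gamma'$ has at least $(p-1)^2/2$ diagonal elements with a given multiplier $m\neq1$. Each of the eight roots takes the value $m$ on at most $2(p-1)$ of them. Since $p>33$, one element remains.
\end{proof}

Let $M/K$ be a totally imaginary quadratic extension, with conjugation $c$ and quadratic character $\eta_M$. A Hecke character of $M$ is \emph{anticyclotomic} if it is trivial on $\A_K^\times$.

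\begin{lemma}\label{lem:char}\
\begin{enumerate}
\item Let $\omega$ be a unitary Hecke character of $K$, and for each real place $v$ let $n_v$ be an integer with $\omega_v(-1)=(-1)^{n_v}$. Then $\omega$ extends to a unitary Hecke character of $M$ that equals $z^{n_v}$ on the unit circle of $M_v$. If $\omega=1$, the extension can be taken unramified above any given prime.
\item Let $v$ be finite and let $x\in(M\otimes K_v)^\times$ not lie in $K_v^\times$. Then $\nu(x)\neq1$ for some anticyclotomic $\nu$ of finite order.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U$ be the norm one torus of $M/K$. The map $x\mapsto x/x^c$ identifies $\A_M^\times/M^\times\A_K^\times$ with $U(\A_K)/U(K)$, and an element of $U(K)$ that is trivial at one place is trivial. So the prescriptions in (1) define a character of a closed subgroup of the id\`ele class group, and this character extends. Since $U(K\otimes\R)$ is compact, $U(K)$ is discrete in $U(\A_{K,f})$. The quotient is profinite and the image of $x$ in it is non-trivial, which proves (2).
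\end{proof}

We will also use the Grunwald--Wang theorem: characters of order dividing $n$ at finitely many odd finite places are the components of a global character $\xi$ of order dividing $n$. Choose a new prime $l\equiv1\pmod n$ that splits completely in a given number field containing $M$. We may require $\xi$ to be totally ramified of order $n$ at one place $w_0\mid l$, and unramified at the other places above $l$. We then call $\xi/\xi^c$ an \emph{auxiliary character of order $n$}. It is anticyclotomic, and all objects chosen before it are understood to be unramified above $l$.

\begin{proposition}\label{prop:tensor}
Suppose that $K/\Q$ is Galois, and let $p>33$ be as in Proposition \ref{prop:primes}. After replacing $K$ by a totally real extension that is Galois over $\Q$ and completely split at $p$, there exist for each $\sigma$ a totally imaginary quadratic extension $M/K$, a character $\mu\colon G_M\to\overline\Z_p^\times$ and a lift $\tilde r\colon G_K\to\GL_2(\Z_p)$ of $r_{\sigma,p}$ with the following properties.
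\begin{enumerate}
\item The character $\psi=\mu/\mu^c$ is algebraic and anticyclotomic. Its archimedean components are trivial on $\Sigma_\sigma$, and are $(z/\bar z)^{\pm1}$ outside $\Sigma_\sigma$.
\item The representation $\rho=\tilde r\otimes\Ind_M^K\mu$ is admissible.
\item For each $v\mid p$ there is a principally polarized abelian surface $B_v/\Q_p$ with good ordinary reduction such that $H^1(B_v,\F_p)$ is symplectically isomorphic to $\bar\rho|_{G_{K_v}}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $r=r_{\sigma,p}$ and $\Sigma=\Sigma_\sigma$. Choose $M$ so that the places above $p$ in $\Sigma$ are inert and the other places above $p$ are split. We first define local characters $\mu_w$ for $w\mid p$.

If $v\in\Sigma$, take $r_v$ and $a$ as in Proposition \ref{prop:primes}, and let $\mu_w=\lambda_{a^{-1}}$ at the place $w\mid v$. If $v\notin\Sigma$, scale $r_v$ so that the trace of Frobenius is $0$ or $1$ modulo $p$, and put $\mu_w=1$ and $\mu_{cw}=(\eps\det r_v)^{-1}$ at the two places above $v$. In both cases the tensor product of $r_v$ with the induction of these characters has multiplier $\eps^{-1}$. It has an unramified Lagrangian subspace. The characteristic polynomial of Frobenius on this subspace is $x^2-a$ in the first case, and that of $r_v$ in the second. So modulo $p$ it is separable and of the form
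\begin{equation}\label{eq:poly}
x^2-a_1x+a_2,\qquad a_1\in\{0,1\},\quad 0<a_2<p.
\end{equation}

Choose $\bar\mu\colon G_M\to\F_p^\times$ with components $\bar\mu_w$ above $p$. By Lemma \ref{lem:char} there is an anticyclotomic Hecke character $\psi_0$, unramified above $p$, with archimedean components as in (1). We choose the signs so that its $p$-adic avatar equals $\mu_w/\mu_{cw}$ on the inertia group at each $w\mid p$. Put
\[ \mu=[\bar\mu]\,\langle\psi_0\rangle^{1/2}, \]
where $[\,\cdot\,]$ is the Teichm\"uller lift, $\langle\,\cdot\,\rangle$ is the pro-$p$ part, and the square root is the pro-$p$ one. Then $\psi/\psi_0$ is anticyclotomic, of finite order and unramified above $p$. This gives (1). The multiplier $m$ of $\Ind\mu$ is the transfer of $[\bar\mu]$. It takes values in $\Z_p^\times$ and is $1$ on complex conjugations.

We look for a lift of $r$ with determinant $\delta=(\eps m)^{-1}$. There are two obstructions. The first is the quadratic character $\det r/\delta$ with values in $\Z_p^\times/\Z_p^{\times2}$. When it vanishes, the second is a class in $H^2(G_K,\{\pm1\})$. Such a lift does exist locally: it is $\diag(1,-1)$ at the real places, and $r_v\otimes(\delta/\det r_v)^{1/2}$ at $v\mid p$, where the character in parentheses is residually trivial. Hence the two obstructions are killed by successive quadratic extensions that are split at $p$ and at infinity. We make these extensions for all $\sigma$ and pass to the Galois closure over $\Q$. This is a solvable extension of $K$, so the residual images still contain $\PSL_2(\F_p)$.

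After a quadratic twist, the lift $\tilde r$ restricts to the chosen local lifts above $p$. Then $\rho|_{G_{K_v}}=r_v\otimes\Ind\mu'$, where $\mu'$ differs from $(\mu_w)_{w\mid v}$ by a residually trivial character $\kappa$. By construction $\kappa\kappa^c=1$ and $\kappa/\kappa^c$ is unramified. So $\kappa$ is unramified, and $\rho$ has the required shape at $v$.

Now multiply $\mu$ by an auxiliary character of order $p-1$ that is trivial above $p$. This preserves everything obtained so far. Inertia at $w_0$ gives the elements $1\otimes\diag(u,u^{-1})$, and the commutator subgroup of $\bar\rho(G_M)$ is $\SL_2(\F_p)\otimes1$. The multiplier is surjective on $G_M$ because $p$ is unramified in $M$. So Lemma \ref{lem:image}(a) applies.

On $G_M$ the adjoint representation of $\rho$ is $1\oplus\Ad r\otimes(1\oplus\psi\oplus\psi^{-1})$. It is pure of weight zero at every finite place, because $\Ad r$ is potentially a summand of $\End H^1(A)$. A Weil--Deligne representation is pure of weight zero exactly when the associated representation of $W\times\SL_2$ is bounded on $W$, for every identification of the coefficients with $\C$. This condition is insensitive to the isogeny $\Sp_4\to\mathrm{PSp}_4$. Hence $\rho$ is pure, and (2) is proved.

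For (3), consider $x^4-a_1x^3+a_2x^2-pa_1x+p^2$ with $a_1,a_2$ as in \eqref{eq:poly}. It is the Weil polynomial of an ordinary abelian surface $B_0/\F_p$. Since $a_2>0$, we can take $B_0$ principally polarized \cite[Theorem 1]{HMNR}. As \eqref{eq:poly} is separable, the unramified Lagrangian $Y$ of $\bar\rho|_{G_{K_v}}$ is isomorphic to $H^1_{\text{\'et}}(B_0\otimes\overline\F_p,\F_p)$. Put $\mathcal O=W(\overline\F_p)$. The symplectic module $\bar\rho|_{G_{K_v}}$ is determined by a class in
\[ H^1(\Q_p,\mathrm{Sym}^2Y\otimes\bar\eps)=\bigl(\mathrm{Sym}^2Y\otimes\mathcal O[1/p]^\times\bigr)^{\Fr}. \]
By Serre--Tate theory \cite{Ka} and Lang's theorem, the principally polarized lifts of $B_0$ to $\Z_p$ realize all the classes in $(\mathrm{Sym}^2Y\otimes\mathcal O^\times)^{\Fr}$, that is, all those of valuation zero. If $v\notin\Sigma$, our class is zero. If $v\in\Sigma$, it comes from the class of $r_v$ in $H^1(\Q_p,\Z_p(\lambda_a\eps))$. The valuation of the latter is an invariant element of $\Z_p(\lambda_a)$, which is zero because $a\neq1$.
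\end{proof}

\begin{proposition}\label{prop:potential}
In the situation of Proposition \ref{prop:tensor}, there is a totally real field $K'\supset K$, Galois over $\Q$ and completely split at $p$, with the following property. For each $\sigma$ the restriction $\rho|_{G_{K'}}$ is admissible, and every admissible lift of $\bar\rho|_{G_{K'}}$ matches $\Pi|\cdot|^{-1/2}$ for a Siegel representation $\Pi$.
\end{proposition}
\begin{proof}
Choose a totally real quadratic extension $N^+/K$ and a totally imaginary quadratic extension $N/N^+$. We do so in such a way that $p$ splits completely in $N$ and the Galois closure $\tilde N$ of $N/K$ is dihedral of degree $8$. By Lemma \ref{lem:char} there is an algebraic Hecke character $\chi_0$ of $N$ that restricts to $\eta_N|\cdot|^{-1}$ on $N^+$ and has archimedean components $\bar z^{-1}$.

Let $q$ be a large prime that splits completely in $\tilde N$, in the field of values of $\chi_0$, in the fields cut out by the $\bar\rho$, and in the splitting fields of the Weil polynomials of the $B_v$. In particular $q\equiv1\pmod p$. Choose two distinct integers in $(0,2\sqrt q)$ that are congruent to $q+1$ modulo $p^2$. They are the traces of ordinary elliptic curves over $\F_q$ with maximal endomorphism rings, and Frobenius acts trivially on the $p$-torsion of these curves. For $v\mid q$ let $B_v$ be the product of their canonical lifts. Then $H^1(B_v,\F_p)\simeq\bar\rho|_{G_{K_v}}$ for all $v\mid pq$. For these $v$ we also have
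\[ H^1(B_v,\F_q)=\beta_1\oplus\beta_2\oplus(\bar\eps\beta_2)^{-1}\oplus(\bar\eps\beta_1)^{-1}, \]
with $\beta_1,\beta_2$ unramified. For $v\mid p$ this holds because the Weil polynomial is separable and $q$ is large.

For each $\sigma$, multiply the $q$-adic character $\chi_0$ by an auxiliary character of order $q-1$ for $N/N^+$, with $l$ split in $\tilde N$. We can arrange that the reduction of the product $\chi$ has these four characters as its components above each $v\mid pq$. The twist can be taken unramified above $q$, because the $q$-adic character $\chi_0$ is unramified at exactly one place of each conjugate pair above $q$.

The representation $\Ind_N^{N^+}\chi$ has determinant $\eps^{-1}$. So $\varrho=\Ind_N^K\chi$ takes values in $\GSp_4(\Z_q)$ and has multiplier $\eps^{-1}$. It is pure. The image of $\bar\varrho$ contains all $\diag(u,1,1,u^{-1})$ and maps onto the Weyl group, and the multiplier is surjective on $G_{\tilde N}$. Hence this image is the normalizer of the diagonal torus.

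Consider the moduli space of principally polarized abelian surfaces $B$ with symplectic isomorphisms $H^1(B,\F_p)\simeq\bar\rho$ and $H^1(B,\F_q)\simeq\bar\varrho$. It is a smooth, geometrically connected variety over $K$. The $B_v$ give local points at all $v\mid pq$. Any real principally polarized surface gives a real point, since involutions of multiplier $-1$ form a single class under $\Sp_4$. We apply Moret-Bailly's theorem, in the form \cite[Proposition 3.1.1]{BLGGT}, to the product of these spaces over all $\sigma$. We obtain a totally real field $K'$, Galois over $\Q$ and completely split at $p$ and $q$, over which the images of the $\bar\rho$ and $\bar\varrho$ do not shrink. We also obtain surfaces $B/K'$ that have the same reductions as the $B_v$ above $p$ and $q$.

By two quadratic automorphic inductions \cite{AC}, the irreducible representation $\varrho|_{G_{K'}}$ comes from a Siegel representation that is ordinary at $q$. By Lemma \ref{lem:image}(b), $H^1(B,\Z_q)$ is admissible. Theorem \ref{th:bcgp}(2) shows that it matches $\Pi_B|\cdot|^{-1/2}$ for a Siegel representation $\Pi_B$, and then so does $H^1(B,\Z_p)$. By Theorem \ref{th:bcgp}(1) with $\ell=q$, the semisimplified parameters of $\Pi_B|\cdot|^{-1/2}$ above $p$ are those of an ordinary abelian surface over $\F_p$. Their eigenvalues all have the same absolute value, so there is no monodromy, and $\Pi_B$ is ordinary at $p$. We conclude by applying Theorem \ref{th:bcgp}(2) at $p$.
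\end{proof}

\section{Hilbert modular forms of weights one and two}\label{sec:hilbert}

In this section we remove the factor $\Ind\mu$. We use freely cyclic base change and automorphic induction \cite{AC}, the adjoint lift \cite{GJ}, and strong multiplicity one.

Let $\Sigma$ be a proper subset of the real places of $K$. A \emph{form of weight $\Sigma$} is a unitary, cuspidal, non-dihedral representation $\pi$ of $\GL_2(\A_K)$ with the following archimedean components. For $v\in\Sigma$, $\pi_v$ is a twist of the discrete series of weight two. For $v\notin\Sigma$, it is a twist of $1\boxplus\mathrm{sgn}$. These conditions at infinity depend only on $\Ad\pi$.

Let $M/K$ be totally imaginary and quadratic. A \emph{companion} of $\pi$ is a unitary Hecke character $\theta$ of $M$ that extends $\omega_\pi^{-1}$ and that, on the unit circle of $M_v$, is trivial for $v\in\Sigma$ and is $z^{\pm1}$ for $v\notin\Sigma$. By Lemma \ref{lem:char}, companions exist for every $M$ and every choice of signs. The character $\psi=\theta/\theta^c$ is algebraic and has infinite order. So $\psi(\Fr_w)$ has infinite order for a set of places $w$ of density one.

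For any Hecke character $\theta$ of $M$, with $\psi=\theta/\theta^c$, we have the identity of local parameters
\begin{equation}\label{eq:wedge}
\wedge^2(\pi\otimes\Ind\theta)=\omega_\pi\,\theta|_{\A_K^\times}\otimes\bigl(1\oplus\Ind\psi\oplus(\Ad\pi\otimes\eta_M)\bigr).
\end{equation}

\begin{lemma}\label{lem:separate}
Let $P$ and $P'$ be two semisimple $\ell$-adic representations of $G_M$, or two isobaric automorphic representations over $M$. Let $\psi$ and $\nu$ be characters such that
\[ P'\oplus P'\psi^{-1}\simeq P\oplus P\psi^{-1}\nu^{-2}. \]
If $P$ and $\psi$ are unramified at a place $w_0$ where $\nu^2$ is ramified, then $P\simeq S\oplus S\psi^{-1}$ for some $S$.
\end{lemma}
\begin{proof}
Let $S$ be the sum of the irreducible, or cuspidal, constituents of $P'$ that are unramified at $w_0$. Now compare the constituents of the two sides that are unramified at $w_0$.
\end{proof}

\begin{proposition}\label{prop:galois}
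Let $\pi$ be a form of weight $\Sigma$ and $\theta$ a companion over $M$. For every $\ell$ there is a semisimple representation $s\colon G_M\to\GL_2(\overline\Q_\ell)$ that matches $\pi_M\theta|\cdot|^{-1/2}$ at all finite $w\nmid\ell$. Its determinant is $\psi\eps^{-1}$.
\end{proposition}
\begin{proof}
The central character of $\pi_M\theta$ is $\psi$. The representation $\AI(\pi_M\theta)$ is cuspidal because $\psi^2\neq1$. Its archimedean parameters are $I\oplus I$, and by \eqref{eq:wedge} it is a Siegel representation. Let $R_\theta$ be the restriction to $G_M$ of the representation given by Theorem \ref{th:bcgp}(1). For $g$ in a local Weil group $W_w$ with $w\nmid\ell$, let $t(g)$ be the trace of $g$ in the parameter of $\pi_M\theta|\cdot|^{-1/2}$. Then
\[ \tr R_\theta(g)=t(g)(1+\psi^{-1}(g)). \]
If $\nu$ is anticyclotomic of finite order, then $\theta\nu$ is again a companion. Take for $\nu$ an auxiliary character of order $3$. By Chebotarev's theorem, Lemma \ref{lem:separate} applies to $P=R_\theta$ and $P'=R_{\theta\nu}\nu^{-1}$. It gives a two-dimensional representation $s_\theta$ with $\tr s_\theta(g)=t(g)$ whenever $\psi(g)\neq-1$.

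We now apply this to all the companions $\theta\nu$. The traces of $s_{\theta\nu}\nu^{-1}$ and $s_\theta$ agree on a set of Frobenius elements of density one, so these representations are isomorphic. Hence $\tr s_\theta(g)=t(g)$ as soon as $\psi\nu^2(g)\neq-1$ for some $\nu$. Let $x\in M_w^\times$ be the image of $g$, and let $v$ be the place below $w$. By Lemma \ref{lem:char}(2), such a $\nu$ exists unless $x^2\in K_v^\times$ inside $(M\otimes K_v)^\times$. This excludes a nowhere dense subset of $W_w$. Both traces are locally constant, so they agree everywhere.
\end{proof}

We say that $r_\sigma$ is \emph{attached} to $\pi$ if $\Ad r_{\sigma,\ell}$ and $\Ad\pi$ have the same Frobenius traces at the places that split completely in some finite extension of $K$, outside a set of density zero. By (K) this does not depend on $\ell$.

\begin{proposition}\label{prop:attached}
If $r_\sigma$ is attached to $\pi$, then every representation $s$ of Proposition \ref{prop:galois} is a lift of $r_{\sigma,\ell}|_{G_M}$. In particular $\Ad r_{\sigma,\ell}$ matches $\Ad\pi$ at all finite $v\nmid\ell$.
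\end{proposition}
\begin{proof}
Write $r=r_{\sigma,\ell}$, and let $r'$ be the projectivization of $s$. Their adjoint representations are isomorphic on an open normal subgroup of $G_M$. After a conjugation, $r$ and $r'$ agree on that subgroup. For $g\in G_M$ the element $r(g)^{-1}r'(g)$ centralizes its image, which is Zariski dense. So $r=r'$. For the last statement, choose $M$ split at $v$.
\end{proof}

\begin{theorem}\label{th:hilbert}
Let $X/K$ be of curve type, with $K=K_F$. There is a totally real field $K'\supset K$, Galois over $\Q$, with the following property. If $K\subset K''\subset K'$ and $K'/K''$ is solvable, then every $r_\sigma|_{G_{K''}}$ is attached to a form of weight $\Sigma_\sigma$ over $K''$.
\end{theorem}
\begin{proof}
Apply Propositions \ref{prop:primes}, \ref{prop:tensor} and \ref{prop:potential} over the Galois closure of $K$. We first work over the resulting field $K'$, and we write $M$, $\mu$, $\psi$ and $\rho$ for the objects obtained by base change.

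The representation $\rho$ comes from a Siegel representation $\Pi$. Let $\nu$ be an auxiliary character of order $p$ that is trivial above $p$. Then $\tilde r\otimes\Ind(\mu\nu)$ is an admissible lift of $\bar\rho$, so it comes from a Siegel representation $\Pi'$. Comparing Satake parameters, we see that Lemma \ref{lem:separate} applies to $P=\Pi_M$ and $P'=\Pi'_M\nu^{-1}$. Thus
\[ \Pi_M=S\boxplus S\psi^{-1}. \]
Since $\Pi$ is cuspidal, $S$ is cuspidal, $\Pi=\AI(S)$ and $S^c=S\psi^{-1}$. The character $\psi$ is trivial on the id\`ele classes fixed by $c$, so $\psi=\theta/\theta^c$ for a unitary Hecke character $\theta$. Then $S\theta^{-1}$ is invariant under $c$, and it is the base change $\pi_M$ of a unitary cuspidal representation $\pi$.

Put $s=\tilde r|_{G_M}\otimes\mu$, so that $\rho|_{G_M}=s\oplus s\psi^{-1}$. If $x\in\C^\times$ has infinite order, then $1+[x]$ is not a zero divisor in $\Z[\C^\times]$. Hence $s$ matches $S|\cdot|^{-1/2}$ at a set of places of density one, and at these places $\Ad r_{\sigma,p}$ matches $\Ad\pi_M$. If $\pi$ were dihedral, the trace of $\Ad\pi_M$ would be $-1$ at half of the places. This contradicts the Zariski density of $r_{\sigma,p}$.

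So $\Ad\pi$ and $\AI(\psi)$ are cuspidal. By \eqref{eq:wedge}, the pole of $L^S(s,\Pi,\wedge^2)$ forces $\theta$ to extend $\omega_\pi^{-1}$. We know the archimedean components of $\psi$, so $\theta_v$ is trivial on the unit circle for $v\in\Sigma_\sigma$, and is $z^{\pm1}$ otherwise. Now compare with $\pi_v\otimes\Ind\theta_v=I\oplus I$. In the first case $\pi_v$ is a twist of the discrete series of weight two. In the second its parameter is scalar on $\C^\times$ and $\omega_{\pi,v}(-1)=-1$, so it is a twist of $1\boxplus\mathrm{sgn}$. This proves the theorem for $K''=K'$.

It remains to descend $\pi$ along a cyclic extension of prime degree. By Proposition \ref{prop:attached}, $\Ad\pi$ is Galois invariant. So it is the base change of a cuspidal representation $\Pi_3$ of $\GL_3$. The central character $\omega$ of $\Pi_3$ has trivial base change, and $\Pi_3^\vee=\Pi_3\chi$ for a character $\chi$ with trivial base change. Then $\omega^2\chi^3=1$, and $\Pi_3(\omega\chi)^{-1}$ is a self-dual descent with trivial central character. By \cite{Ra2} it equals $\Ad\pi_0$ for a non-dihedral cuspidal $\pi_0$, which we may take unitary. The real places split in the extension, so $\pi_0$ has weight $\Sigma_\sigma$. By definition, $r_\sigma$ is attached to $\pi_0$.
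\end{proof}

\section{The $L$-functions}\label{sec:L}

We no longer assume that $K=K_F$. The local $L$-factors and $\epsilon$-factors of a motive are defined as usual by its Hodge structures and its $\ell$-adic Weil--Deligne representations, and $\Lambda$ denotes the completed $L$-function.

\begin{theorem}\label{th:main}
Let $K$ be a totally real field, and let $X/K$ be
\begin{itemize}
\item[(i)] a K3 surface with maximal real multiplication, or
\item[(ii)] an abelian fourfold of type III, or
\item[(iii)] an abelian variety of unitary type.
\end{itemize}
Put $V=H^i(X)$, with $i=2$ in case (i) and $i=1$ otherwise. Then $L(V,s)$ continues meromorphically to $\C$, and
\[ \Lambda(V,s)=\epsilon(V,s)\,\Lambda(V,i+1-s). \]
In cases (ii) and (iii), $V$ is potentially automorphic. In case (i) the transcendental part of $V$ is potentially automorphic, and the order of the pole of $L(V,s)$ at $s=2$ is the Picard rank of $X$ over $K$.
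\end{theorem}
\begin{proof}
Let $K'$ be given by Theorem \ref{th:hilbert} for $X$ over $K_F$. By Brauer's theorem and the inductivity of $\Lambda$ and $\epsilon$, it suffices to prove each functional equation below after base change to the intermediate fields over which $K'$ is solvable. Local $\gamma$-factors depend only on semisimplified parameters. So it is enough to find a standard or Rankin--Selberg $L$-function with the right archimedean parameters, which matches at each finite place the $\ell$-adic realizations for $\ell$ prime to that place.

\emph{Case (i).} We have $V(1)=\mathrm{NS}\oplus T$, and $\mathrm{NS}$ contributes an Artin $L$-function. Over $K_F$ the motive $\wedge^3_FT$ is spanned by Hodge classes. So it is given by a character $\delta$ with values in the roots of unity $\{\pm1\}$ of $F$, and $T\simeq\g\otimes\delta$. The group $\Gal(K_F/K)$ permutes freely the components $T_\sigma=\Ad r_\sigma\otimes\delta$. Hence $L(T,s)$ is a product of $L$-functions of some of the $T_\sigma$ over $K_F$.

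Over a field $K''$ as in Theorem \ref{th:hilbert}, Proposition \ref{prop:attached} shows that $T_\sigma$ matches $\Ad\pi\otimes\delta$ at every finite place. At a real place both have Hodge types $(-1,1),(0,0),(1,-1)$ if the place is in $\Sigma_\sigma$, and type $(0,0)$ otherwise. On both, complex conjugation has eigenvalues $\delta(c)(1,-1,-1)$. This gives the functional equation. The partial $L$-functions of the cuspidal representations $\Ad\pi\otimes\delta$ are holomorphic and non-zero at $1$. By purity, so are the omitted factors of $L(T,s)$. The pole therefore comes from $\mathrm{NS}$ alone.

\emph{Case (iii).} Let $E$ be the geometric endomorphism algebra and $K_E$ its field of definition. The maximal real subfield of $E$ is $F$. Complex conjugations act non-trivially on $E$, because they reverse a definite signature. So $K_E$ is a totally imaginary quadratic extension of $K_F$. As before, $L(V,s)$ is a product of $L$-functions over $K_E$ of two-dimensional components $V_\varphi$, for embeddings $\varphi\colon E\to\C$. Each $V_\varphi$ is a compatible system that lifts $r_\sigma$, with $\sigma=\varphi|_F$.

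Let $K''$ and $\pi$ be as in Theorem \ref{th:hilbert}, and put $M=K''K_E$. The algebraic character $\det V_\varphi$ has archimedean components $(z\bar z)^{-1}$ on $\Sigma_\sigma$, and $z^{-2}$ or $\bar z^{-2}$ elsewhere. Choose the signs of a companion $\theta$ so that $\psi|\cdot|^{-1}$ has the same components. For one $\ell$, Proposition \ref{prop:attached} gives $V_\varphi=s\otimes\chi$, and the determinants show that $\chi$ has finite order. By Chebotarev's theorem the same equality holds for all $\ell$. So $V_\varphi$ matches $\pi_M\theta\chi|\cdot|^{-1/2}$ at every finite place. At infinity both are sums of two characters of the form $z^{-1}$ or $\bar z^{-1}$, with the same determinant. So they agree there as well.

\emph{Case (ii).} Let $\mathcal B$ be the quaternion algebra. By \cite{MZ} we have $V_\ell\otimes\overline\Q_\ell=V_1\otimes V_2\otimes W$, where the two factors of $\g$ act on $V_1$ and $V_2$, and $\mathcal B$ acts on $W$. The Galois action on $\mathcal B$ is a homomorphism $G_K\to\mathcal B^\times/\Q^\times$ with finite image. The image embeds in $\GL_3(\Q)$, so it has no element of order $5$ and is solvable. By Tate's theorem the homomorphism lifts to an Artin representation $\alpha$ on $W$. Then
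\[ V_\ell\otimes\overline\Q_\ell=\xi\otimes\alpha \]
for a representation $\xi$ on $V_1\otimes V_2$; this is the decomposition of \cite{FG}. By (F), $\xi$ is irreducible on every open subgroup. Hence the set $\mathcal P$ of unramified places with $\tr\xi(\Fr_v)\neq0$ has density one. Up to a character of finite order, $\det\xi=\eps^{-2}$.

We may assume that $K'/K$ is solvable. Let $K_2$ be the quadratic \'etale $K$-algebra defined by the permutation of $V_1$ and $V_2$. Theorem \ref{th:hilbert} gives a form $\pi$ over $K_2$, which is a pair of forms if $K_2$ is split. Above each real place of $K$ it has weight two at one place and weight one at the other. Write $\As$ for tensor induction along $K_2/K$. By \cite{Ra1} and \cite{Kr} there is an isobaric representation $\As\pi$ of $\GL_4(\A_K)$ with the corresponding parameters at all places. We claim that there is a Hecke character $\chi$ of $K$ such that $\xi$ matches $\As\pi\otimes\chi$ at all finite $v\nmid\ell$.

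Let $M/K$ be totally imaginary and quadratic. Choose a companion over $M\otimes K_2$, with Galois representation $s$. By Proposition \ref{prop:attached}, $\xi|_{G_M}$ and $\As s$ define conjugate homomorphisms to $\PGL_2\wr S_2$. So $\xi|_{G_M}=\As s\otimes\chi'$ for a character $\chi'$. Since $\det s=\psi\eps^{-1}$, the determinants show that $\chi'^4$ is algebraic, with archimedean components $z^4$ or $\bar z^4$. The field $M$ has algebraic characters with any prescribed components $z$ or $\bar z$, so $\chi'$ itself is algebraic. Therefore $\xi|_{G_M}$ matches $(\As\pi)_M\otimes\chi_M$ at all finite $w\nmid\ell$, for a Hecke character $\chi_M$.

For almost every $v\in\mathcal P$ that splits in $M$, the value of $\chi_M$ at either place above $v$ is the quotient of the traces of $\xi$ and of $\As\pi$ at $v$. This value does not depend on the place above $v$, nor on $M$. In particular $\chi_M$ is the base change of a character of $K$. Fix one field $M_0$, and a character $\chi_0$ of $K$ with base change $\chi_{M_0}$. For $M\neq M_0$, the characters $\chi_M$ and $\chi_0$ have the same base change to $MM_0$. So $\chi_M$ is the base change of $\chi_0\eta_{M_0}^{e(M)}$ for some $e(M)\in\{0,1\}$.

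If $M$ and $M'$ are distinct and different from $M_0$, then $M_0\not\subset MM'$, because the third quadratic subextension of $MM'$ is totally real. So infinitely many $v\in\mathcal P$ split in $MM'$ and are inert in $M_0$, and this gives $e(M)=e(M')$. Every finite place splits in some $M\neq M_0$. The claim follows, with $\chi=\chi_0\eta_{M_0}^{e(M)}$.

The Frobenius traces on $V_\ell$ do not depend on $\ell$, and those of $\As\pi$ are non-zero on a set of density one. Hence the representation $\chi\otimes\alpha$ of the global Weil group does not depend on $\ell$. At a real place, the weights of $\pi$ show that $\As\pi\otimes\chi$ has parameter $(I\oplus I)|\cdot|^t$ for some $t$, and the determinant gives $t=-1/2$. Its tensor product with $\alpha$ is the sum of four copies of $I|\cdot|^{-1/2}$, which is the parameter of $V$. Finally, $\alpha$ is automorphic by the Langlands--Tunnell theorem \cite{Tu}. The Rankin--Selberg $L$-function of $\As\pi\otimes\chi$ and $\alpha$ is therefore the one that we need. Over the solvable extension cut out by $\alpha$ we have $V=\xi\oplus\xi$, which is automorphic by base change.
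\end{proof}

\section{Examples}\label{sec:ex}

We close with two families over $\Q$ to which Theorem \ref{th:main} applies.

\subsection*{Example.} Elsenhans and Jahnel \cite{EJ} found explicit K3 surfaces over $\Q$ of geometric Picard rank $16$ with real multiplication by $F=\Q(\sqrt2)$. They are obtained from double planes branched along six lines. The field $K_F$ contains $F$ and has degree at most $2$, so $K_F=F$. The $L$-function of the transcendental part is then that of the three-dimensional representation $\Ad r_\sigma\otimes\delta$ of $G_F$. Its Hodge--Tate weights are $(-1,0,1)$ at one embedding and $(0,0,0)$ at the other. By Theorem \ref{th:main}, the Hasse--Weil zeta function of each of these surfaces is meromorphic on $\C$ and satisfies the expected functional equation.

\subsection*{Example.} For $t\in\Q\setminus\{\pm2\}$, consider the curve of genus four
\[ y^2=x(x^4-1)(x^4+tx^2+1), \]
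which belongs to the families studied in \cite{CLV}. The maps $(x,y)\mapsto(-x,iy)$ and $(x,y)\mapsto(1/x,iy/x^5)$ generate a quaternion group of order $8$, whose central involution is the hyperelliptic one. So the algebra $(-1,-1)_\Q$ acts on the Jacobian up to isogeny. Whenever the Jacobian is geometrically simple it is of type III. The zeta function of the curve is then meromorphic on $\C$ and satisfies the expected functional equation.

\end{document}
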